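# A Polynomial Improvement of Bishop's Volume–Diameter Bound via Controlled Brownian Motion

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the largest possible volume of a closed $n$-dimensional Riemannian manifold with nonnegative Ricci curvature and diameter $D$. Bishop's theorem bounds it by $\omega_nD^n$, the volume of a Euclidean ball of radius $D$. We prove that it is at most $n^{-c}\omega_nD^n$ for an absolute constant $c>0$ and all large $n$. Flat tori show that $c$ cannot exceed $1$, so the optimal constant decays polynomially in the dimension. The key tool is a comparison, in relative entropy, between Brownian motion conditioned on its endpoint and a Euclidean Brownian bridge. If the volume were too large, this comparison would let us damp the noise in a few directions and reach two points at distance greater than $D$. We make no assumption on sectional curvature, injectivity radius or topology.

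## 1 Introduction

Volume comparison is one of the basic ways in which Ricci curvature controls global geometry. Let $M$ be a closed connected Riemannian manifold of dimension $n$, with $\mathrm{Ric}\ge0$ and diameter $D$. Since $M$ is a ball of radius $D$ around any of its points, Bishop's theorem gives

$$\mathrm{vol}(M)\le\omega_nD^n,\tag{1.1}$$

where $\omega_n$ is the volume of the Euclidean unit ball. The *isodiametric problem* asks for the optimal constant

$$I_n:=\sup\Big\{\frac{\mathrm{vol}(M)}{\omega_n\,\mathrm{diam}(M)^n}\;:\;\dim M=n,\ \mathrm{Ric}\ge0\Big\}.$$

The proof of (1.1) uses a single base point, whereas the diameter constrains all pairs of points. One therefore expects (1.1) to be wasteful. The question of how much it can be improved was recently raised again by Lai and Sun [12].

### Motivation for studying $I_n$

For surfaces, the problem goes back to Alexandrov's conjecture on the area of a convex surface of given intrinsic diameter; see [4] and the account in [12].

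In high dimension, it contains a classical problem of discrete geometry. The diameter of a flat torus $\mathbb R^n/\Lambda$ is the covering radius of $\Lambda$, and $\omega_nD^n/\mathrm{vol}$ is the density of the associated covering by balls. Coxeter, Few and Rogers [5] proved that this density is at least $(e^{-3/2}+o(1))n$. Rogers [15] proved that it can be at most $n\log^3n$ for large $n$. An upper bound on $I_n$ is thus a covering bound that has to survive curvature.

## 2 Overview of Main Results

**Our main result**, Theorem 1 in Section 6, is that $I_n\le n^{-c}$ for all large $n$. Together with Rogers' lattices, it gives

$$\frac1{n\log^3n}\le I_n\le n^{-c}.$$

This determines $\log(1/I_n)$ up to a constant factor. We do not determine the exponent, and our value of $c$ is very small.

The closest earlier work is that of Lai and Sun [12], who use oppositely coupled geodesic random walks. They obtain area–diameter inequalities for oriented surfaces, and improve (1.1) by a factor of two for Ricci-flat K3 surfaces. Their general inequality involves a diagonal density that depends on the manifold, and it reduces to (1.1) on flat tori. Grove and Petersen [10] treat the radius in place of the diameter, under a sectional curvature bound. The argument of [5] relies on Euclidean Delaunay simplices. We know of no published bound that implies $I_n\to0$.

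**Our first tool** is a Gaussian model for Brownian motion (Section 4). Conditionally on the endpoint at a late time, the early part of a suitable driving noise is close to a Euclidean Brownian bridge. The error is controlled by a deficit of Fisher information, which is in turn controlled by volume. The construction builds on Bismut's formula [3, 8], and the entropy deficit that we use is the one studied by Ni [14].

**Our second tool** is a low-rank theorem for Brownian motion tilted toward a point (Section 5). If the volume is large, the slope of the bridge lies almost entirely in a subspace of dimension much less than $n$, outside a polynomially small event. This step is in the spirit of the Gaussian structure theorems of Eldan [6] and of Eldan, Lehec and Shenfeld [7]. The idea of then suppressing the noise in a few dangerous directions comes from the discrepancy walk of Lovett and Meka [13].

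## 3 Preliminaries: Standing Assumptions and Notation

We argue by contradiction, and work throughout under two assumptions. The first is a normalization.

**Assumption 1.** $M$ is closed and connected, $\mathrm{Ric}\ge0$, and $\mathrm{diam}(M)=n=\dim M$.

**Assumption 2.** The ratio $\theta:=\omega_nn^n/\mathrm{vol}(M)$ satisfies $\theta\le e^L$, where $L:=c\log n$ and $c:=10^{-16}$.

In every statement, $n$ is larger than an absolute constant. We fix

$$\varepsilon:=10^{-5},\qquad T:=20L,\qquad t:=10^{13}L,\qquad\lambda:=e^{-10t}=n^{-1/100}.$$

A time horizon $\tau\in[n^{1/3}/2,n^{1/3}]$ is chosen in Lemma 1.

Let $\mu$ be the normalized volume. Let $B$ be Brownian motion with generator $\frac12\Delta$, let $P_r$ be its semigroup, and let $p_r$ be its kernel with respect to volume. We write $\mathrm{KL}$ for relative entropy and $\mathrm{TV}$ for total variation distance, so $\mathrm{TV}\le\sqrt{\mathrm{KL}/2}$. The Gaussian tail function is $\bar\Phi$, and $G$ is a standard Gaussian vector in $\mathbb R^n$.

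We use five known consequences of $\mathrm{Ric}\ge0$.

**(F1) Bishop's inequality.** In polar coordinates $(\rho,v)$ around any point, $\mu$ is dominated by $\theta(\rho/n)^{n-1}d\rho\,dv$ on $\{\rho\le n\}$. Here $dv$ is the uniform probability on the unit sphere.

**(F2) Laplacian comparison** [11]. We have $\Delta d(o,\cdot)\le(n-1)/d(o,\cdot)$ as distributions. If $y_0\in\mathbb R^n$ and $|y_0|\ge d(o,B_0)$, then $d(o,B_r)$ is stochastically dominated by $|y_0+\sqrt rG|$.

**(F3) Damped parallel transport** [3, 8, 11]. Let $W_r:T_{B_0}M\to T_{B_r}M$ solve $DW_r=-\frac12\mathrm{Ric}\,W_r\,dr$ with $W_0=I$. Then $\|W_r\|\le1$, and for Lipschitz $\varphi$,
$$\nabla P_r\varphi(y)=\mathbb E_y[W_r^*\nabla\varphi(B_r)].$$

**(F4) Gaussian inequalities for the heat kernel** [1, 2]. Let $F$ be $1$-Lipschitz, and fix $y$ and $r$. By the logarithmic Sobolev inequality and Herbst's argument, $s^{-1}\log P_re^{sF}(y)-sr/2$ is nonincreasing in $s>0$. By the Bakry–Ledoux isoperimetric inequality, $\mathbb P_y(F(B_r)\ge a)\le\bar\Phi(\zeta)$ implies $\mathbb P_y(F(B_r)\ge a+\rho)\le\bar\Phi(\zeta+\rho/\sqrt r)$ for $\rho\ge0$.

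**(F5) The dimensional evolution variational inequality** [9, Theorem 3.17]. Let $h_x(r):=-\int p_r(x,z)\log p_r(x,z)\,dz$, and let $\mathcal W_x(r)$ be the $2$-Wasserstein distance between $p_r(x,\cdot)$ and $\mu$. Then $\mathcal W_x$ is continuous on $[0,\infty)$ and locally absolutely continuous on $(0,\infty)$. For almost every $r$,
$$\frac d{dr}\mathcal W_x(r)^2\le n\Big(1-\exp\frac{\log\mathrm{vol}(M)-h_x(r)}n\Big).$$

Finally, for $o\in M$ we put

$$f_o:=n-d(o,\cdot).$$

The diameter bound says that $f_o\ge0$ everywhere.

### 3.1 An illustrative example: the flat torus

This example only serves as intuition. On $\mathbb R^n/\Lambda$, the function $f_o$ is the maximum of the functions $n-|y-q|$, where $q$ ranges over the lifts of $o$. Near distance $n$, each of these evolves under Brownian motion like a one-dimensional Brownian motion with drift $-1/2$. At a typical point, about $\theta e^a$ of them exceed $-a$.

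Run Brownian motion for a time $T$ that is a large multiple of $\log\theta$, and remove the noise along the gradients of the $\theta^{O(1)}$ largest functions. If these gradients span few dimensions, the corresponding functions fall by about $T/2$. The remaining ones are unlikely to rise to $0$. We reach a point with $f_o<0$, which is impossible.

On a curved manifold there is no such list of functions, and the point we reach is exponentially atypical. The next two sections address these difficulties.

## 4 A Gaussian Model for Brownian Motion

Define the *Fisher deficit*

$$\chi_r(x):=n-r\int|\nabla_x\log p_r(x,z)|^2\,p_r(x,z)\,dz.$$

It is nonnegative (Appendix A.1) and vanishes in Euclidean space.

**Lemma 1.** *There is $\tau\in[n^{1/3}/2,n^{1/3}]$ such that $\int\chi_\tau\,d\mu\le6\log n$.*

We fix this $\tau$ from now on.

### Construction of the model

Fix $x\in M$ and identify $T_xM$ with $\mathbb R^n$. Under $\mathbb P$, let $B$ start at $x$, and let $\beta$ be an independent Brownian motion in $\mathbb R^n$. Let $(\mathcal F_r)$ be their filtration. With $dB$ the Itô differential, set

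$$X_r:=\int_0^rW_v^*\,dB_v+\int_0^r(I-W_v^*W_v)^{1/2}\,d\beta_v.$$

By Lévy's theorem, $X$ is a standard $(\mathcal F_r)$-Brownian motion in $\mathbb R^n$. Write

$$z:=B_\tau,\qquad\xi=\xi(z):=\nabla_x\log p_\tau(x,z).$$

Let $\gamma_a$ denote the density of $N(0,aI)$. For $r<\tau$, put

$$\Gamma_r(m,z):=\frac{\gamma_{r(1-r/\tau)}(m-r\xi(z))}{\gamma_r(m)}.$$

For fixed $z$, the process $\Gamma_r(X_r,z)$ is the density martingale that turns $X$ into a Brownian bridge from $0$ to $\tau\xi(z)$.

On $\mathcal F_r\vee\sigma(z)$, take the product of $\mathbb P|_{\mathcal F_r}$ and $p_\tau(x,z)\,dz$ as reference measure. The true law $\mathbb P$ has density $p_{\tau-r}(B_r,z)/p_\tau(x,z)$. We define the **model** $\mathbb P^\flat$ to have density $\Gamma_r(X_r,z)$. These definitions are consistent in $r$, and $z$ has the same law under both measures.

**Lemma 2.** *For $r<\tau$, on $\mathcal F_r\vee\sigma(z)$,*
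$$\mathrm{KL}(\mathbb P\,\|\,\mathbb P^\flat)\le\frac{r\,\chi_\tau(x)}{2(\tau-r)}.$$

### Proof sketch for Lemmas 1 and 2

The information that $\mathcal F_r$ carries about $z$ is at most its Euclidean value. Bismut's formula shows that the linear regression of $X_r$ on $\xi$ already accounts for nearly all of this amount. The remainder is the relative entropy in Lemma 2.

For Lemma 1, we integrate (F5) to show that the entropy of the heat kernel is within $O(\log n)$ of its Euclidean value. The averaged Fisher deficit is twice the derivative of this gap in $\log r$. Full proofs are in Appendix A.

## 5 Brownian Motion Tilted Toward a Point

We smooth $f_o$ by the potentials

$$U^o_{s,r}:=\frac1s\log P_re^{sf_o}-\frac{(s-1)r}2.$$

By (F3) they are $1$-Lipschitz, and by (F4) they are nonincreasing in $s$. For $r\le\tau$, we also set

$$H^o_r:=P_{\tau-r}e^{2f_o},\qquad b^o_r:=\nabla\log H^o_r.$$

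Then $|b^o_r|\le2$.

**Lemma 3.** *For every $o\in M$:*

1. *$H^o_r(y)\ge e^{\tau-r-1}$ for all $y\in M$ and $r\le\tau$.*
2. *$\mu\{x:U^o_{3/2,\tau}(x)\le2L\}\ge0.7$.*

The first bound holds at every point. The second holds only at typical points, and our aim is to make the two conflict.

Let $\nu_o$ and $\nu^\flat_o$ be the measures $\mathbb P$ and $\mathbb P^\flat$ reweighted by $e^{2f_o(z)}/H^o_0(x)$. Under $\nu_o$, the process $B$ has drift $b^o_r(B_r)$, and $X$ has drift

$$V_r:=W_r^*b^o_r(B_r),\qquad|V_r|\le2.$$

Each $\nu_o$ is far from $\mathbb P$, so Lemma 2 does not apply to it directly. However, the drift points in a nearly isotropic direction when $o$ is random. For random elements $o\in M$ and $Y$, write $\mathrm{Ent}(o\mid Y):=\mathbb E\,\mathrm{KL}(\mathrm{Law}(o\mid Y)\,\|\,\mu)$.

**Lemma 4.** *Suppose that $\mathrm{Ent}(o\mid Y)\le3\tau$, and that $Y$ determines a point $y$ and a vector $e\in T_yM$ with $|e|\le1$. Then, for $r<\tau$,*
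$$\mathbb E\langle b^o_r(y),e\rangle^2\le100\tau/n.$$

As a result, the tilt becomes invisible after averaging over $o$.

**Lemma 5.** *Let $\pi$ be a probability on $M$ with $\mathrm{KL}(\pi\,\|\,\mu)\le2$, and let $0\le T_0<\tau$. For each $o$, let $\varrho_o$ be an $\mathcal F_{T_0}$-measurable probability density with $\mathbb E_{\mathbb P}[\varrho_o\log\varrho_o]\le\tau/2$. Draw $o$ from $\pi$, draw the path on $[0,T_0]$ from $\varrho_o\mathbb P$, and continue $B$ on $[T_0,\tau]$ with drift $b^o$. With $\bar\varrho:=\int\varrho_o\,\pi(do)$, the marginal law $\mathbb Q$ of the path satisfies*
$$\mathrm{KL}(\mathbb Q\,\|\,\mathbb P)\le\mathbb E_{\mathbb P}[\bar\varrho\log\bar\varrho]+50\tau^2/n.$$

We now select the directions to be damped. Define

$$\bar V:=\frac1t\int_0^tV_r\,dr,\qquad S_o:=\mathbb E_{\mathbb P}[\bar V\otimes\bar V].$$

Let $\Pi_o$ be the spectral projection of $S_o$ onto the eigenvalues that are at least $\lambda$. Since $\operatorname{tr}S_o\le4$,

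$$\operatorname{rank}\Pi_o\le4/\lambda=4n^{1/100},\qquad\Pi_o\le S_o/\lambda.\tag{5.1}$$

**Proposition 1.** *Suppose that $x$ and $o$ satisfy*
$$U^o_{3/2,\tau}(x)\le2L,\qquad\mathrm{TV}(\nu_o,\nu_o^\flat)\le n^{-1/8}\ \text{ on }\mathcal F_{3t}\vee\sigma(z).\tag{5.2}$$
*Then $\nu_o(|\Pi_o\xi|<1.9)\le e^{-30L}$.*

### Proof sketch for Proposition 1

The first condition in (5.2) forces the tilted path to move at nearly the maximal speed $2$. In the model, the increments of $X$ over three consecutive blocks of length $t$ are exchangeable. Hence estimates of the drift made from the first two blocks must nearly agree.

Under $\mathbb P$ these two estimates are independent, so their components outside the range of $\Pi_o$ are almost never correlated. Those components must therefore be small. Appendix B proves the three lemmas, and Appendix C proves the proposition.

## 6 The Isodiametric Inequality

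**Theorem 1.** *There are absolute constants $c>0$ and $n_0$ such that every closed connected Riemannian manifold of dimension $n\ge n_0$ with $\mathrm{Ric}\ge0$ satisfies*
$$\mathrm{vol}(M)\le n^{-c}\,\omega_n\,\mathrm{diam}(M)^n.$$

### Discussion of Theorem 1

**In terms of the diameter,** the theorem says that
$$\mathrm{diam}(M)\ge\Big(1+\frac{c\log n}n\Big)\Big(\frac{\mathrm{vol}(M)}{\omega_n}\Big)^{1/n}.$$
The correction has the optimal order, by Rogers' lattices. The theorem applies in particular to all closed Ricci-flat manifolds of large dimension.

**The exponent is not optimized.** The proof gives $c=10^{-16}$, with most of the loss occurring in Proposition 1. It is natural to conjecture that $I_n=n^{-1+o(1)}$. Our method does not reach this, since Lemma 5 needs $\tau\ll\sqrt n$ and we can damp fewer than $\tau$ directions.

### Proof sketch of Theorem 1

Start at a typical point $x$, and choose $o$ at random. During $[0,T]$, reduce the variance of $\Pi_oX_T$ by a factor of four. Then continue with drift $b^o$.

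Averaged over $o$, this path is nearly Brownian, so the Gaussian model remains accurate. In the model, Proposition 1 shows that the damping multiplies the expected value of $H^o$ by about $e^{-1.35T}$ or less. Lemma 3 allows a decrease by a factor of only about $e^{-T-4L}$. Since $T=20L$, this is a contradiction. The full proof is in Appendix D.

## References

1. D. Bakry, I. Gentil and M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators.* Springer, 2014.
2. D. Bakry and M. Ledoux. Lévy–Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. *Invent. Math.* 123, 1996.
3. J.-M. Bismut. *Large Deviations and the Malliavin Calculus.* Birkhäuser, 1984.
4. E. Calabi and J. Cao. Simple closed geodesics on convex surfaces. *J. Differential Geom.* 36, 1992.
5. H. S. M. Coxeter, L. Few and C. A. Rogers. Covering space with equal spheres. *Mathematika* 6, 1959.
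6. R. Eldan. Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. *Geom. Funct. Anal.* 28, 2018.
7. R. Eldan, J. Lehec and Y. Shenfeld. Stability of the logarithmic Sobolev inequality via the Föllmer process. *Ann. Inst. Henri Poincaré Probab. Stat.* 56, 2020.
8. K. D. Elworthy and X.-M. Li. Formulae for the derivatives of heat semigroups. *J. Funct. Anal.* 125, 1994.
9. M. Erbar, K. Kuwada and K.-T. Sturm. On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces. *Invent. Math.* 201, 2015.
10. K. Grove and P. Petersen. Volume comparison à la Aleksandrov. *Acta Math.* 169, 1992.
11. E. P. Hsu. *Stochastic Analysis on Manifolds.* American Mathematical Society, 2002.
12. M. Lai and G. Sun. Isodiametric inequalities via coupled geodesic random walks. arXiv:2612.45814.
13. S. Lovett and R. Meka. Constructive discrepancy minimization by walking on the edges. *SIAM J. Comput.* 44, 2015.
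14. L. Ni. The entropy formula for linear heat equation. *J. Geom. Anal.* 14, 2004.
15. C. A. Rogers. Lattice coverings of space. *Mathematika* 6, 1959.

## Appendix A: The Gaussian Model

The appendices are organized as follows. Theorem 1 (Appendix D) uses Lemmas 1–5 and Proposition 1. Proposition 1 (Appendix C) uses Lemma 3. Lemma 5 uses Lemma 4.

### A.1 Proof of Lemma 2

This proof is valid for every starting point and every horizon $\tau>0$.

**Step 1: A regression identity.** Fix $z\in M$ and $r<\tau$. Itô's product rule and (F3) give
$$\mathbb E[X_r\,p_{\tau-r}(B_r,z)]=\int_0^r\mathbb E[W_v^*\nabla p_{\tau-v}(B_v,z)]\,dv=r\,\nabla_xp_\tau(x,z).$$
Thus $\mathbb E[X_r\mid z]=r\xi$. Jensen's inequality gives $r^2\mathbb E|\xi|^2\le nr$. Letting $r\uparrow\tau$, we obtain $\chi_\tau(x)\ge0$.

**Step 2: Information in the true law.** Given $z$, the process $B$ has drift $\nabla\log p_{\tau-v}(\cdot,z)$. Girsanov's theorem and the nonnegativity of $\chi_{\tau-v}(B_v)$ give
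$$\mathbb E\log\frac{p_{\tau-r}(B_r,z)}{p_\tau(x,z)}=\frac12\int_0^r\mathbb E|\nabla\log p_{\tau-v}(B_v,z)|^2\,dv\le\frac n2\log\frac\tau{\tau-r}.$$

**Step 3: Information captured by the model.** Put $a:=r(1-r/\tau)$. By Step 1,
$$\mathbb E|X_r-r\xi|^2=nr-r^2\mathbb E|\xi|^2=na+r^2\chi_\tau(x)/\tau.$$
Since $\mathbb E|X_r|^2=nr$, it follows that
$$\mathbb E\log\Gamma_r(X_r,z)=\frac n2\log\frac\tau{\tau-r}-\frac{r\,\chi_\tau(x)}{2(\tau-r)}.$$
Subtracting this identity from the inequality of Step 2 proves the lemma. ∎

### A.2 Proof of Lemma 1

**Step 1: The entropy deficit.** Let
$$\mathcal N(r):=\frac n2\log(2\pi er)-\int h_x(r)\,\mu(dx).$$
By (F2), $\mathbb E_x\,d(x,B_r)^2\le nr$. Gibbs' inequality and Bishop's inequality then give
$$h_x(r)\le\frac n2+\log\int e^{-d(x,z)^2/2r}\,dz\le\frac n2\log(2\pi er).$$
So $\mathcal N\ge0$. We have $h_x'(r)=\frac12\int|\nabla_z\log p_r|^2p_r\,dz$, and $p_r$ is symmetric. Therefore
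$$\mathcal N'(r)=\frac1{2r}\int\chi_r\,d\mu\ge0.\tag{A.1}$$

**Step 2: Integrating (F5).** Put $r_1:=4n^{1/3}$ and $a:=\sqrt{nr_1}\le n$. We have $\mathcal W_x(0)\le n$. By (F2) and the triangle inequality, $\mathcal W_x(r_1)\ge(\mathcal W_x(0)-a)_+$. Hence
$$\mathcal W_x(0)^2-\mathcal W_x(r_1)^2\le2na-a^2.$$
Integrating (F5) over $[0,r_1]$ gives
$$\int_0^{r_1}\exp\frac{\log\mathrm{vol}(M)-h_x(r)}n\,dr\le2\sqrt{nr_1}.$$
Average over $x$ using Jensen's inequality, and substitute $\mathrm{vol}(M)=\omega_nn^n/\theta$. By Stirling's formula,
$$\int_0^{r_1}e^{\mathcal N(r)/n}\frac{dr}{2\sqrt{rr_1}}\le\Big(\frac{\theta\,(2\pi e/n)^{n/2}}{\omega_n}\Big)^{1/n}\le(2\theta\sqrt n)^{1/n}\le n^{1/n}.$$

**Step 3: Choosing $\tau$.** The measure $dr/(2\sqrt{rr_1})$ is a probability on $[0,r_1]$, and it gives mass $1/2$ to $[r_1/4,r_1]$. By Jensen's inequality, the mean of $\mathcal N$ under this measure is at most $\log n$. Since $\mathcal N$ is nonnegative and nondecreasing, $\mathcal N(n^{1/3})\le2\log n$.

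Integrating (A.1) over $[n^{1/3}/2,n^{1/3}]$, we find $\tau$ in this interval with $\int\chi_\tau\,d\mu\le4\log n/\log2\le6\log n$. ∎

## Appendix B: Potentials and Isotropy

### B.1 Proof of Lemma 3

We drop the index $o$.

**Step 1: The lower bound.** Let $r\le\tau$, and let $e_1$ be a unit vector in $\mathbb R^n$. Since $d(o,y)\le n$, (F2) gives
$$P_re^{2f}(y)\ge\mathbb E\exp\big(2n-2|ne_1+\sqrt rG|\big).$$
Shift the Gaussian $\sqrt rG$ by $-2re_1$, which costs relative entropy $2r$. Jensen's inequality yields
$$\log P_re^{2f}(y)\ge2n-2\sqrt{(n-2r)^2+nr}-2r\ge r-\frac{2r^2}{n-2r}\ge r-1.$$
This proves part 1.

**Step 2: A flux bound.** Let $g:=e^f$ and $\sigma:=g\cdot\big((n-1)/d(o,\cdot)-1\big)_+$. By (F2), $\Delta g\ge-\sigma$. By (F1),
$$\int\sigma\,d\mu\le\theta\int_0^{n-1}\frac d{d\rho}\Big[e^{n-\rho}(\rho/n)^{n-1}\Big]\,d\rho\le2\theta.$$
For $r,A\ge0$, put $\psi:=(P_rg-A)_+$. Kato's inequality gives $\Delta\psi\ge-P_r\sigma$. Hence, for $u>0$,
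$$P_u\psi-\psi\ge-\frac12\int_0^uP_{r+v}\sigma\,dv.$$
The left side has integral zero, so its positive and negative parts have equal integrals. Therefore
$$\int(P_u\psi-\psi)_+\,d\mu\le\theta u.\tag{B.1}$$

**Step 3: A tail bound at typical points.** Now fix
$$u:=\log^2n,\qquad r:=\tau-u,\qquad A:=20\theta\tau.$$
By (F1), $\mu(g>a)\le\theta/a$ for $a\ge1$. Applied to $g$ itself, (B.1) gives $\int(P_rg-g)_+\,d\mu\le\theta\tau$. Thus $\mu(P_rg>A)\le1/5$.

Apply (B.1) again, now to $\psi=(P_rg-A)_+$. On a set of $x$ of measure at least $0.7$, we have $\psi(x)=0$ and $P_u\psi(x)\le10\theta u$.

Fix such an $x$. Put $F:=\log P_rg=U_{1,r}$ and $\kappa:=20\theta u$. Markov's inequality gives
$$\mathbb P_x(F(B_u)\ge a)\le\kappa e^{-a}\qquad\text{for }a\ge\log(2A).\tag{B.2}$$

**Step 4: Raising the exponent.** Define $\zeta$ by $\bar\Phi(\zeta)=\kappa e^{-u/2}$. Then $1\le\zeta\le\sqrt u$. The bound $\bar\Phi(\zeta)\ge e^{-\zeta^2/2}/(6\zeta)$ gives $\zeta^2\ge u-3L$, and so $\zeta\ge\sqrt u-3L/\sqrt u$.

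Use (B.2) at $a=u/2$, then (F4), then the inequality $\bar\Phi(\zeta+y)\le\bar\Phi(\zeta)e^{-\zeta y-y^2/2}$. For $\rho\ge0$, we get
$$\mathbb P_x\Big(F(B_u)\ge\frac u2+\rho\Big)\le\kappa\exp\Big(-\frac u2-\Big(1-\frac{3L}u\Big)\rho-\frac{\rho^2}{2u}\Big).$$
Integrate the tail separately below $\log(2A)$, between $\log(2A)$ and $u/2$, and above $u/2$:
$$P_ue^{3F/2}(x)\le(2A)^{3/2}+3\kappa e^{u/4}+\frac32\kappa\sqrt{2\pi u}\,\exp\Big(\frac{3u}8+\frac{3L}2+\frac{9L^2}{2u}\Big)\le e^{3u/8+3L}.$$
The last step uses $\log\kappa\le L+O(\log\log n)$. Since $U_{3/2,r}\le F$, the semigroup property gives
$$\exp\Big(\frac32U_{3/2,\tau}(x)+\frac{3u}8\Big)=P_ue^{\frac32U_{3/2,r}}(x)\le e^{3u/8+3L}.$$
This proves part 2. ∎

### B.2 Proof of Lemma 4

For a uniform unit vector $v\in\mathbb R^n$, the even moments of $\sqrt n\,v_1$ are at most those of a standard Gaussian. Thus $\mathbb Ee^{nv_1^2/4}\le\sqrt2$.

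For almost every $o$, the vector $\nabla f_o(y')$ is the direction of the minimizing geodesic from $y'$ to $o$. By (F1), for all $y'$ and all $e'\in T_{y'}M$ with $|e'|\le1$,
$$\int\exp\Big(\frac n4\langle\nabla f_o(y'),e'\rangle^2\Big)\,\mu(do)\le2\theta.\tag{B.3}$$

Given $(o,Y)$, run Brownian motion from $y$ for time $\tau-r$, reweighted by the value of $e^{2f_o}$ at its endpoint. Call this path $\omega$, its endpoint $y'$, and its damped transport $W$. By (F3),
$$\langle b^o_r(y),e\rangle=2\,\mathbb E[\langle\nabla f_o(y'),We\rangle\mid o,Y].$$
The drift of $\omega$ has norm at most $2$, so its relative entropy with respect to Brownian motion is at most $2\tau$. The chain rule gives $\mathrm{Ent}(o\mid Y,\omega)\le5\tau$.

Apply the Donsker–Varadhan inequality to (B.3), conditionally on $(Y,\omega)$ and with $e'=We$. With Jensen's inequality, this gives
$$\mathbb E\langle b^o_r(y),e\rangle^2\le\frac{16}n\big(5\tau+\log(2\theta)\big)\le\frac{100\tau}n.\qquad∎$$

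### B.3 Proof of Lemma 5

The joint law of $o$ and the path has relative entropy at most $2+\tau/2+2\tau\le3\tau$ with respect to $\mu\otimes\mathbb P$. Hence $\mathrm{Ent}(o\mid\mathcal F_r)\le3\tau$ for all $r$.

Under $\mathbb Q$, the process $B$ has drift $a_r:=\mathbb E[b^o_r(B_r)\mid\mathcal F_r]$ on $[T_0,\tau]$. Let $e:=a_r/|a_r|$, with $e=0$ when $a_r=0$. Lemma 4 gives
$$\mathbb E|a_r|^2=\mathbb E\big[|a_r|\,\langle b^o_r(B_r),e\rangle\big]\le(\mathbb E|a_r|^2)^{1/2}(100\tau/n)^{1/2}.$$
So $\mathbb E|a_r|^2\le100\tau/n$. Girsanov's theorem gives
$$\mathrm{KL}(\mathbb Q\,\|\,\mathbb P)=\mathbb E_{\mathbb P}[\bar\varrho\log\bar\varrho]+\frac12\int_{T_0}^\tau\mathbb E|a_r|^2\,dr,$$
and the lemma follows. ∎

## Appendix C: Proof of Proposition 1

**Step 0: Conventions.** We drop the index $o$ and put $\Pi^\perp:=I-\Pi$. Call an event *negligible* if its probability is $O(e^{-100L})$. By (5.2), this has the same meaning under $\nu$ and $\nu^\flat$. Since $\varepsilon^2t=1000L$, an event of probability $e^{-\varepsilon^2t/8}$ is negligible. Each inequality obtained below by discarding events holds outside a negligible event, and only a bounded number of events are discarded.

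Let $A_j:=X_{jt}-X_{(j-1)t}$ for $j=1,2,3$. On $\mathcal F_{3t}$, we have
$$\frac{d\nu^\flat}{d\mathbb P}=R(X_{3t}),\qquad R(m):=\int\Gamma_{3t}(m,z)\,\nu(dz).\tag{C.1}$$
The important point is that this density depends only on $X_{3t}$.

**Step 1: The likelihood ratio is nearly maximal.** Let $Z_r:=H_r(B_r)/H_0(x)$, the density of $\nu$ on $\mathcal F_r$. Put $\alpha:=1-\varepsilon$. Monotonicity in $s$ gives
$$H_t=\exp(2U_{2,\tau-t}+\tau-t)\le\exp(2U_{2\alpha,\tau-t}+\tau-t).$$
By the semigroup property and (5.2),
$$P_te^{2\alpha U_{2\alpha,\tau-t}}(x)=\exp\big(2\alpha U_{2\alpha,\tau}(x)+(2\alpha^2-\alpha)t\big)\le e^{4L+(2\alpha^2-\alpha)t}.$$
Since $H_0(x)\ge e^{\tau-1}$, we obtain $\mathbb E_{\mathbb P}Z_t^\alpha\le e^{1+4L-2\alpha\varepsilon t}$. Therefore
$$\nu\big(\log Z_t\le(2-4\varepsilon)t\big)\le e^{\varepsilon(2-4\varepsilon)t}\,\mathbb E_{\mathbb P}Z_t^\alpha\le e^{1+4L-2\varepsilon^2t},$$
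so this event is negligible.

**Step 2: The tilt is carried by $X$.** Define
$$J:=\int_0^t\langle V,dX\rangle,\qquad Y:=\exp\Big(J-\frac12\int_0^t|V|^2\,dr\Big).$$
The $\mathbb P$-martingale $N:=\int\langle b,dB\rangle-\int\langle V,dX\rangle$ has bounded bracket and is orthogonal to $X$. Its stochastic exponential at time $t$ is $Z_t/Y$. By Girsanov's theorem, $X$ remains a Brownian motion under $(Z_t/Y)\mathbb P$. By (C.1),
$$\mathbb E_{\nu^\flat}[Z_t/Y]=\mathbb E_{\mathbb P}R(X_{3t})=1.$$
Markov's inequality and Step 1 now give $\log Y\ge\log Z_t-\varepsilon t\ge(2-5\varepsilon)t$.

Under $\nu$, the variable $N_0:=J-\int_0^t|V|^2\,dr$ is the terminal value of a martingale with bracket at most $4t$. So $N_0\le\varepsilon t$, and
$$J=2\log Y-N_0\ge(4-11\varepsilon)t.$$

**Step 3: The first block predicts the third.** Work under $\mathbb P$ in the filtration $\mathcal G_r:=\mathcal F_r\vee\sigma(X_{3t})$. There
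$$dX_r=\eta_r\,dr+d\widetilde X_r,\qquad\eta_r:=\frac{X_{3t}-X_r}{3t-r},$$
where $\widetilde X$ is a Brownian motion. Thus $J-\langle\bar V,A_3\rangle=N_1+N_2$, with
$$N_1:=\int_0^t\langle V,d\widetilde X\rangle,\qquad N_2:=\frac1t\int_0^t\langle V_r,\,t\eta_r-A_3\rangle\,dr.$$
For $r\le t$ and given $\mathcal G_r$, the vector $t\eta_r-A_3$ is centered Gaussian with covariance at most $tI$. Using Jensen's inequality in $r$ for $N_2$, we get
$$\mathbb E_{\mathbb P}[e^{aN_i}\mid X_{3t}]\le e^{2a^2t}\qquad(a\in\mathbb R,\ i=1,2).$$
By (C.1), these bounds also hold under $\nu^\flat$. Hence $N_1,N_2\le\varepsilon t$, and
$$\langle\bar V,A_3\rangle\ge(4-13\varepsilon)t.\tag{C.2}$$

**Step 4: Exchanging the first two blocks.** Using independent auxiliary randomness, sample $\bar V'$ from the $\mathbb P$-conditional law of $\bar V$ given $A_1=m$, evaluated at $m=A_2$.

Under $\mathbb P$, the objects $(\bar V,A_1)$, $(\bar V',A_2)$ and $A_3$ are independent, and the first two have the same law. The weight (C.1) is symmetric in $A_1$ and $A_2$. So (C.2) also holds for $\bar V'$.

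Let $w$ be any vector determined by $\mathcal F_{2t}$ and the auxiliary randomness. Under $\nu$, the drift of $X$ has norm at most $2$. Therefore
$$\langle w,A_3\rangle\le(2+\varepsilon)|w|\,t\tag{C.3}$$
except with probability $e^{-\varepsilon^2t/2}$. Taking $w=\bar V+\bar V'$ gives $|\bar V+\bar V'|\ge4-15\varepsilon$. Since $|\bar V|,|\bar V'|\le2$, the parallelogram identity yields
$$|\bar V-\bar V'|^2\le120\varepsilon.$$

**Step 5: The drift is close to the range of $\Pi$.** Under $\mathbb P$, the vectors $\bar V$ and $\bar V'$ are independent with the same law. Hence
$$\mathbb E_{\mathbb P}\langle\Pi^\perp\bar V,\Pi^\perp\bar V'\rangle^2=\operatorname{tr}\big[(\Pi^\perp S\Pi^\perp)^2\big]\le4\lambda.$$
The bound $|b|\le2$ gives $\mathbb E_{\mathbb P}Z_{2t}^2\le e^{8t}$. By the Cauchy–Schwarz and Markov inequalities,
$$\nu\big(\langle\Pi^\perp\bar V,\Pi^\perp\bar V'\rangle>\varepsilon\big)\le e^{4t}\,\frac{2\sqrt\lambda}\varepsilon=\frac{2e^{-t}}\varepsilon.$$
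This event is negligible. Consequently,
$$|\Pi^\perp\bar V|^2\le|\bar V-\bar V'|^2+2\langle\Pi^\perp\bar V,\Pi^\perp\bar V'\rangle\le122\varepsilon.$$
Combining (C.2) with (C.3) for $w=\Pi^\perp\bar V$, we obtain
$$\langle\Pi\bar V,A_3\rangle\ge\big(4-13\varepsilon-(2+\varepsilon)\sqrt{122\varepsilon}\big)t\ge3.9\,t.\tag{C.4}$$

**Step 6: From the drift to $\xi$.** Under $\nu^\flat$, given $z$ and $\mathcal F_t$, the increment $A_3$ is Gaussian with covariance at most $tI$ and mean
$$t\xi-\frac t{\tau-t}(X_t-t\xi).$$
By (5.1), $\mathbb E_{\nu^\flat}|\Pi(X_t-t\xi)|^2\le4t\,n^{1/100}$. Markov's inequality gives $|\Pi(X_t-t\xi)|\le\varepsilon\tau/4$. The Gaussian part of $\langle\Pi\bar V,A_3\rangle$ has variance at most $4t$, so it is at most $\varepsilon t$. Hence
$$\langle\Pi\bar V,A_3\rangle\le(2|\Pi\xi|+2\varepsilon)t.$$
With (C.4), this gives $|\Pi\xi|\ge1.9$ outside a negligible event. For large $n$, that event has $\nu$-probability at most $e^{-30L}$. ∎

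## Appendix D: Proof of Theorem 1

Suppose that the inequality fails for $c=10^{-16}$ and some large $n$. After rescaling, Assumptions 1 and 2 hold.

**Step 0: Choosing the base point.** By Lemma 1, we have $\chi_\tau(x)\le60\log n$ on a set of measure at least $0.9$. By Lemma 3 and Fubini's theorem, the set
$$O_x:=\{o:U^o_{3/2,\tau}(x)\le2L\}$$
has measure at least $1/2$ for a set of $x$ of measure at least $0.4$. Fix $x$ with both properties. Lemma 2 gives
$$\mathrm{TV}(\mathbb P,\mathbb P^\flat)\le n^{-1/7}\qquad\text{on }\mathcal F_{3t}\vee\sigma(z).\tag{D.1}$$

**Step 1: Choosing the targets.** Let $\delta(z)\in[0,1]$ be the total variation distance on $\mathcal F_{3t}$ between $\mathbb P(\cdot\mid z)$ and $\mathbb P^\flat(\cdot\mid z)$. Reweighting by a function of $z$ preserves these conditional laws. Thus
$$\mathbb E_{\mathbb P}\,\delta(z)\le n^{-1/7},\qquad\mathrm{TV}(\nu_o,\nu^\flat_o)=\mathbb E_{\nu_o}\delta(z).$$
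Apply Lemma 5 with $T_0=0$ and with $\pi$ uniform on $O_x$. The average of the measures $\nu_o$ is within $5\tau/\sqrt n\le5n^{-1/6}$ of $\mathbb P$ in total variation. Hence the average of $\mathrm{TV}(\nu_o,\nu_o^\flat)$ over $O_x$ is at most $n^{-1/7}+5n^{-1/6}$.

By Markov's inequality, (5.2) holds on a set $O$ with $\mu(O)\ge1/4$. From now on, $\pi$ is uniform on $O$, so $\mathrm{KL}(\pi\,\|\,\mu)\le\log4<2$.

**Step 2: The damped path is nearly Brownian.** Let $k_o:=\operatorname{rank}\Pi_o$ and $k:=4n^{1/100}$, so that $k_o\le k$. Define
$$\varrho_o(m):=2^{k_o}\exp\Big(-\frac{3|\Pi_om|^2}{2T}\Big).$$
Under $\varrho_o(X_T)\mathbb P$, the vector $\Pi_oX_T$ is centered Gaussian with covariance $(T/4)\Pi_o$. The relative entropy of this measure with respect to $\mathbb P$ is at most $k$.

Let $\mathbf Q$ be the joint law of $o$ and the path described in Lemma 5, with $T_0=T$ and densities $\varrho_o(X_T)$. Let $\mathbb Q$ be its path marginal. Put
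$$a:=\mathbb E_{\mathbf Q}[\Pi_oX_T\mid X_T],\qquad e:=a/|a|,$$
with $e=0$ when $a=0$. Then $\nabla\log\bar\varrho(X_T)=-3a/T$. The Gaussian logarithmic Sobolev inequality gives
$$\mathbb E_{\mathbb P}[\bar\varrho\log\bar\varrho]\le\frac9{2T}\,\mathbb E_{\mathbf Q}|a|^2.$$
We have $|a|=\mathbb E_{\mathbf Q}[\langle\Pi_oX_T,\Pi_oe\rangle\mid X_T]$ and $|\Pi_oe|\le1$. Two applications of Cauchy–Schwarz give
$$\mathbb E_{\mathbf Q}|a|^2\le\big(\mathbb E_{\mathbf Q}|\Pi_oX_T|^4\big)^{1/2}\big(\mathbb E_{\mathbf Q}|\Pi_oe|^2\big)^{1/2}\le kT\big(\mathbb E_{\mathbf Q}|\Pi_oe|^2\big)^{1/2}.$$

Let $B'$ be an independent Brownian motion from $x$, with damped transport $W'$. Then $\mathrm{Ent}(o\mid X_T,B')\le2+k\le3\tau$. By (5.1), the definition of $S_o$, and Lemma 4,
$$\mathbb E_{\mathbf Q}|\Pi_oe|^2\le\frac1{\lambda t}\int_0^t\mathbb E\langle b^o_r(B'_r),W'_re\rangle^2\,dr\le\frac{100\tau}{\lambda n}.$$
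Lemma 5 now yields
$$\mathrm{KL}(\mathbb Q\,\|\,\mathbb P)\le45k\sqrt{\frac\tau{\lambda n}}+\frac{50\tau^2}n=o(1).\tag{D.2}$$

**Step 3: The model is accurate along the damped path.** Consider the event
$$E:=\big\{p_{\tau-T}(B_T,z)\le2\,p_\tau(x,z)\,\Gamma_T(X_T,z)\big\},$$
which does not depend on $o$. On its complement, $d\mathbb P/d\mathbb P^\flat>2$ on $\mathcal F_T\vee\sigma(z)$. By (D.1), $\mathbb P(E^c)\le2n^{-1/7}$. By (D.2) and Pinsker's inequality,
$$\mathbf Q(E)=1-o(1).\tag{D.3}$$

**Step 4: The model contradicts the diameter bound.** Under $\mathbf Q$, given $o$ and $\mathcal F_T$, the endpoint $z$ has density
$$\frac{e^{2f_o(z)}\,p_{\tau-T}(B_T,z)}{H^o_T(B_T)}.$$
By Lemma 3, the denominator is at least $e^{\tau-T-1}$, wherever $B_T$ lies. By (5.2) and monotonicity in $s$, we have $H^o_0(x)\le e^{\tau+4L}$. The definition of $E$ therefore gives
$$\mathbf Q(E\mid o)\le2e^{1+4L+T}\int\mathbb E_{\mathbb P}\big[\varrho_o(X_T)\Gamma_T(X_T,z)\big]\,\nu_o(dz),\tag{D.4}$$
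where $z$ is held fixed in the inner expectation.

That expectation is the mean of $\varrho_o$ under $N(T\xi,\,T(1-T/\tau)I)$. It equals
$$\Big(1-\frac{3T}{4\tau}\Big)^{-k_o/2}\exp\Big(-\frac{3T\,|\Pi_o\xi|^2}{2(4-3T/\tau)}\Big)\le2\exp\Big(-\frac38T\,|\Pi_o\xi|^2\Big),$$
where we used $kT/\tau=o(1)$.

Now $\frac38(1.9)^2>1.35$ and $T=20L$. Proposition 1 and (D.4) give, for every $o\in O$,
$$\mathbf Q(E\mid o)\le4e^{1+24L}\big(e^{-27L}+e^{-30L}\big)=o(1).$$
This contradicts (D.3). All the $o(1)$ terms depend only on $n$, so the contradiction holds for every $n$ above an absolute constant $n_0$. ∎
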